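\documentclass[12pt]{amsart}

\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\rat}{\dashrightarrow}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\NE}{\overline{\mathrm{NE}}}

\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title{Fourier--Mukai partners and Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

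\begin{abstract}
  We determine the dimensions and Kodaira dimensions in which
  Kawamata's conjecture on the finiteness of Fourier--Mukai partners
  holds.  In every dimension \(n \geq 3\) it fails for every Kodaira
  dimension less than \(n\), and it is true for all varieties of
  general type.  The same statements hold for the Iitaka dimension of
  the anticanonical class.
\end{abstract}

\maketitle

\section{Introduction}

Given a smooth complex projective variety \(X\), write \(D(X)\) for its
bounded derived category, and \(\FM(X)\) for the set of its
\emph{Fourier--Mukai partners}: the isomorphism classes of smooth
projective varieties \(Y\) admitting a \(\C\)-linear exact equivalence
\(D(Y) \cong D(X)\).  Kawamata conjectured that \(\FM(X)\) is always
finite~\cite[Conjecture 1.5]{kawamata}.  This holds in dimension at
most two~\cite{bridgelandmaciocia},~\cite{kawamata}, and in any
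dimension the set is countable~\cite{aneltoen}.  Lesieutre disproved
the conjecture by showing that the blow-up of \(\P^3\) at eight very
general points has infinitely many partners~\cite{lesieutre}.

That threefold is rational, and one may ask how much of the conjecture
survives when the canonical class is more positive, or more negative.
We find the exact range of Kodaira dimensions \(\kappa(X)\), and of
anticanonical Iitaka dimensions \(\kappa^-(X) = \kappa(X,-K_X)\), to
which Lesieutre's theorem extends.

\begin{theorem*}
\leavevmode
\begin{enumerate}
\item[(a)] Let \(n \geq 3\) and \(k \in \{-\infty,0,1,\dots,n-1\}\).
  Each of the pairs \((k,-\infty)\) and \((-\infty,k)\) occurs as
  \((\kappa(X),\kappa^-(X))\) for a smooth projective \(n\)-fold \(X\)
  with \(\FM(X)\) infinite.  For \(n=3\), one can take \(X\) to be
  simply connected, of Picard rank at most \(5\), and rational whenever
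  \(\kappa(X) = -\infty\).
\item[(b)] If \(X\) is a smooth projective variety of any dimension
  such that \(K_X\) or \(-K_X\) is big, then \(\FM(X)\) is finite.
\end{enumerate}
In particular, Kawamata's conjecture holds for all varieties of
dimension \(n\) and Kodaira dimension \(k\) if and only if \(n \leq 2\)
or \(k = n\).  The same is true with \(\kappa^-\) in place of
\(\kappa\).
\end{theorem*}

\noindent The proof has three parts.
\begin{enumerate}
\item Certain threefolds fibered in curves of genus one carry a
  fiberwise translation of infinite order which is a composition of
  flops.  Blowing up the translates of a point, or of a curve, gives
  infinitely many derived-equivalent threefolds
  (Lemmas~\ref{equivalent} and~\ref{distinct}).
\item If \(\pm K_X\) is big, then all partners of \(X\) are isomorphic
  to \(X\) in codimension one, and there is a single ample
  \(\Q\)-divisor on \(X\) whose whole \(\Q\)-linear system is klt on
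  every one of them.
\item Only finitely many small modifications of \(X\) have this
  property (Proposition~\ref{finite}).
\end{enumerate}

Finiteness of \(\FM(X)\) is known for several special classes, among
them abelian varieties~\cite{orlov},~\cite{favero} and toric
varieties~\cite{kawamatatoric}.  The results closest to (b) are the
theorem of Bondal and Orlov that \(\FM(X)\) has one element when \(\pm
K_X\) is ample~\cite{bondalorlov}, and the theorem of Kawamata that all
partners are \(K\)-equivalent to \(X\) when \(\pm K_X\) is
big~\cite[Theorem 1.4]{kawamata}.  If \(\pm K_X\) is nef as well as
big, (b) follows from Kawamata's theorem and the finiteness of models
in~\cite{bchm}.  The point of (b) is that nefness is not needed.

Step (3) relies on recent progress in the minimal model program.  The
idea of bounding Cartier indices through local volumes and a big linear
system is due to Han, Qi and Zhuang~\cite{hqz}, and rests on a theorem
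of Xu and Zhuang~\cite{xuzhuang}.  Hashizume~\cite{hashizume} combined
this bound with lengths of extremal rays, induction on dimension, and
the finiteness of inverse steps of the program to prove termination for
klt pairs with big boundary; see also~\cite{termination}, which works
with families of models satisfying a uniform klt bound.
Proposition~\ref{finite} is a finiteness statement of the same kind,
and no novelty is claimed for its method.  We prove it in full, in the
form required by step (2).  In step (1), moving the center of a blow-up
by flops is Lesieutre's idea, and the flops we use are the familiar
involutions of hypersurfaces of Wehler type (cf.~\cite{cantatoguiso}).

One value of the pair \((\kappa,\kappa^-)\) is not decided by the
theorem.  If both entries are nonnegative, then \(K_X\) is torsion and
the pair is \((0,0)\).  We have neither a proof nor a counterexample in
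this case.  A proof would imply that a smooth Calabi--Yau threefold has
only finitely many minimal models up to isomorphism.

\section{The examples}

We construct one sequence of threefolds for each row of the following
table, in which \(B\) is a surface and \(L\) is a very ample class on
it.
\[
\begin{array}{c|ccc|cc}
\text{row} & B & L & \text{center} & \kappa & \kappa^- \\ \hline
1 & \P^2 & \cO(4) & \text{point} & 2 & -\infty \\
2 & \P^1 \times \P^1 & \cO(3,2) & \text{point} & 1 & -\infty \\
3 & \P^2 & \cO(3) & \text{point} & 0 & -\infty \\
4 & \P^1 \times \P^1 & \cO(1,2) & \text{point} & -\infty & -\infty \\
5 & \P^1 \times \P^1 & \cO(1,1) & \text{point} & -\infty & 0 \\
6 & \P^2 & \cO(1) & \text{point} & -\infty & 1 \\
7 & \P^2 & \cO(1) & \text{curve} & -\infty & 2
\end{array}
\]
Fix a point \(b \in B\) and, in row 7, a line \(\ell\) through \(b\).
Let
\[
V \subset B \times \P^1 \times \P^1
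\]
be a very general member of \(|L + 2h_1 + 2h_2|\), where \(h_1,h_2\)
are the hyperplane classes of the last two factors, and let \(f : V \to
B\) be the projection.  Then \(V\) is smooth, \(f_*\cO_V = \cO_B\), and
\(K_V = f^*(K_B+L)\).  By the Lefschetz theorem, \(V\) is simply
connected and has the same Picard group as the ambient fourfold.

The fiber \(F = f^{-1}(b)\) is a very general curve of bidegree
\((2,2)\).  It is smooth of genus one, and the class \(\tau =
(h_1-h_2)|_F\) has infinite order.  Indeed, for each \(m>0\) the
condition \(m\tau = 0\) is closed, and it does not hold identically,
because any two non-isomorphic line bundles of degree two on a genus
one curve embed it in \(\P^1 \times \P^1\).

For \(i = 1,2\), let \(\pi_i : V \to B \times \P^1\) be the projection
which retains the factor corresponding to \(h_i\).  It has degree two.
Its positive-dimensional fibers lie over the common zeros of the three
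coefficients of a binary quadratic form.  These coefficients are
general sections of a very ample bundle on a threefold, so \(\pi_i\)
contracts only finitely many curves.  Let \(B^\circ \subset B\) be the
complement of the images of these curves, for both values of \(i\), and
put \(V^\circ = f^{-1}(B^\circ)\).  By generality, \(B^\circ\) contains
\(b\), and in row 7 it contains \(\ell\).

The covering involution \(\iota_i\) of \(\pi_i\) is regular on
\(V^\circ\) and preserves the fibers of \(f\).  For \(x \in F\) we have
\(x + \iota_i(x) \sim h_i|_F\).  Hence the automorphism \(g = \iota_1
\iota_2\) of \(V^\circ\) acts on \(F\) as translation by \(\tau\).

In rows 1--6, let \(Z\) be a point of \(F\).  In row 7, the surface \(S
= f^{-1}(\ell)\) is the blow-up of \(\P^1 \times \P^1\) at the eight
base points of a general pencil of curves of bidegree \((2,2)\).  Here
we let \(Z\) be one of the eight exceptional curves, which is a section
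of \(S \to \ell\).  In all cases, set
\[
Z_j = g^j(Z), \qquad X_j = \Bl_{Z_j} V \qquad (j \in \mathbb Z).
\]
The \(Z_j\) are pairwise distinct, since the points \(Z_j \cap F\) are.
Each \(X_j\) is simply connected, with Picard rank \(4\) or \(5\).  We
write \(E\) for its exceptional divisor and, in row 7, \(H\) for the
pullback of the class of a line in \(B\).

\begin{lemma}
\label{iitaka}
The values of \(\kappa(X_j)\) and \(\kappa^-(X_j)\) are those in the
table.  In rows 4--7, \(X_j\) is rational.
\end{lemma}
\begin{proof}
  In rows 1--3 we have \(\kappa(X_j) = \kappa(B,K_B+L)\), which is
  \(2\), \(1\) and \(0\) respectively.  The class \(K_{X_j}\) is
  effective and nonzero, so \(\kappa^-(X_j) = -\infty\).

  In rows 4--7 the equation of \(V\) is linear in the coordinates of
  one factor, so \(V\) is rational.  In rows 4--6, the map \(f\) is
  smooth at \(Z_j\), so \(H^0(X_j,-mK_{X_j})\) is the space of sections
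  of \(-m(K_B+L)\) vanishing to order at least \(2m\) at \(b\).  The
  bundles in question are \(\cO(m,0)\), \(\cO(m,m)\) and \(\cO(2m)\),
  and for \(m>0\) these spaces have dimensions \(0\), \(1\) and
  \(2m+1\).  In row 7 we have \(-K_{X_j} = 2H-E\).  Both \(E\) and
  \(H-E\) are effective, the latter because \(Z_j \subset S\).  Thus
  \(\kappa^-(X_j) = \kappa(X_j,H) = 2\).
\end{proof}

\begin{lemma}
\label{equivalent}
The categories \(D(X_j)\) are all equivalent.
\end{lemma}
\begin{proof}
  Let \(V \to W \to B \times \P^1\) be the Stein factorization of
  \(\pi_i\).  As a normal double cover of a smooth variety, \(W\) is
  Gorenstein, and \(\iota_i\) acts regularly on it.  The resolution \(V
  \to W\) is small, so it is crepant and \(W\) is terminal.  It
  identifies \(V^\circ\) with an open subset of \(W\).  For a point or
  smooth projective curve \(T \subset V^\circ\), we therefore have
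  crepant resolutions
  \[
  \Bl_T V \longrightarrow \Bl_T W \cong \Bl_{\iota_i(T)} W
  \longleftarrow \Bl_{\iota_i(T)} V .
  \]
  Two projective crepant resolutions of a projective threefold with
  terminal singularities have equivalent derived categories, by a
  theorem of Bridgeland~\cite[Theorem 1.1]{bridgeland}.  Applying this
  to \(\iota_2\) and then to \(\iota_1\) gives \(D(X_j) \cong
  D(X_{j+1})\).
\end{proof}

To tell the \(X_j\) apart, we first control the automorphisms of \(V\).

\begin{lemma}
\label{orbits}
Each orbit of \(\Aut(V)\) on the set of subvarieties of \(V\) contains
only finitely many of the \(Z_j\).
\end{lemma}
\begin{proof}
  We claim that \(\Aut(V)\) acts on \(\Pic(V)\) through a finite group.
  Write the ambient fourfold as a product of projective spaces, with
  hyperplane classes \(e_1,\dots,e_r\).  The projection forgetting the
  \(i\)-th factor contracts a curve \(C_i \subset V\) if that factor is
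  \(\P^2\).  It also does so if the factor is a \(\P^1\) in which the
  equation has degree at most two, because three sections of an ample
  bundle on a threefold have a common zero.  Such a curve satisfies
  \(e_i \cdot C_i > 0\) and \(e_j \cdot C_i = 0\) for \(j \neq i\).
  Outside row 2 all the \(C_i\) exist.  The nef cone is then spanned by
  the \(e_i\), and automorphisms permute these classes.

  In row 2, the class \(e_1 = K_V\) is invariant.  The curves
  \(C_2,C_3,C_4\) exist and span the cone \(\NE(V) \cap e_1^\perp\), so
  a subgroup of finite index fixes their classes.  An element of this
  subgroup sends \(e_i\) to \(e_i + m_ie_1\) for \(i \geq 2\).  Since
  \(e_1^2 = e_i^2 = 0\) and \(e_1e_i \neq 0\) in \(H^4(V,\Q)\), we get
  \(m_i=0\).  This proves the claim.

  It follows that \(\Aut(V)\) preserves a very ample class, and so is a
  linear algebraic group.  In row 7, the curves in one orbit have the
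  same degree with respect to this class.  The \(Z_j\) are distinct
  \((-1)\)-curves on \(S\), and only finitely many such curves have a
  given degree.

  In rows 1--6, let \(\Gamma \subset \Aut(V)\) be the subgroup of
  finite index acting trivially on \(\Pic(V)\).  It permutes the fibers
  of \(f\), since \(f\) is defined by \(|f^*L|\).  An element of
  \(\Gamma\) taking one point of \(F\) to another thus lies in the
  stabilizer of \(F\).  This stabilizer is a linear algebraic group, so
  its identity component acts trivially on the genus one curve \(F\).
  Hence every orbit of \(\Gamma\), and so every orbit of \(\Aut(V)\),
  meets \(F\) in a finite set.
\end{proof}

\begin{lemma}
\label{distinct}
Each isomorphism class contains \(X_j\) for only finitely many \(j\).
\end{lemma}
\begin{proof}
  Consider rows 1--6 first.  Call a divisor on a smooth projective
  threefold \(X\) an \emph{exceptional plane} if it is isomorphic to
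  \(\P^2\), with normal bundle \(\cO(-1)\).  Two distinct exceptional
  planes \(E',E''\) are disjoint.  Otherwise they would share a curve
  \(C\), with \(E' \cdot C < 0\) because \(C \subset E'\), and \(E'
  \cdot C > 0\) because \(E'|_{E''}\) is ample.  The classes of the
  exceptional planes are therefore linearly independent, and there are
  finitely many of them.

  Suppose that there are isomorphisms \(\phi_j : X_j \to X\) for
  infinitely many \(j\).  Infinitely many of these take \(E\) to the
  same plane.  For two such indices \(j\) and \(k\), the map
  \(\phi_k^{-1}\phi_j\) descends to an automorphism of \(V\) taking
  \(Z_j\) to \(Z_k\).  This contradicts Lemma~\ref{orbits}.

  In row 7, a member of \(|{-K_{X_j}}| = |2H-E|\) comes from a conic in
  \(B\) containing \(f(Z_j) = \ell\).  The moving part of this system
  is thus \(|H|\).  An isomorphism \(X_j \to X_k\) must then preserve
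  \(H\), hence the class \(E = K + 2H\), and hence the divisor \(E\).
  The fibers of \(E \to Z_j\) are exactly the curves in \(E\) of
  \(H\)-degree zero.  So the isomorphism again descends to an
  automorphism of \(V\) taking \(Z_j\) to \(Z_k\), and
  Lemma~\ref{orbits} applies.
\end{proof}

Higher dimensions are reached by taking products, for which a weak form
of cancellation is enough (cf.~\cite{fujita}).

\begin{lemma}
\label{cancel}
Up to isomorphism, a smooth projective variety \(W\) has only finitely
many direct factors \(X\) with \(H^1(X,\cO_X) = 0\).
\end{lemma}
\begin{proof}
  The cone \(\Nef(W)\) is closed, contains no line, and has nonempty
  interior.  We may therefore fix a basis of \(N^1(W)\) consisting of
  generators of extremal rays of this cone.  If \(W = X \times T\) and
  \(H^1(X,\cO_X)=0\), then \(N^1(W) = N^1(X) \oplus N^1(T)\) and
  \(\Nef(W) = \Nef(X) \times \Nef(T)\).  Each basis vector lies in one
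  of the two summands, so \(N^1(X)\) is spanned by a subset of the
  basis.  This subspace determines the curves contracted by \(W \to
  X\), and so it determines \(X\).
\end{proof}

\begin{proof}[Proof of part \textup{(a)} of the Theorem]
  For \(n = 3\), combine Lemmas~\ref{iitaka}, \ref{equivalent}
  and~\ref{distinct}.  In general, let \(T\) be a product of \(n-3\)
  smooth curves.  The varieties \(X_j \times T\) are
  derived-equivalent, since the external product of two Fourier--Mukai
  equivalences is an equivalence~\cite[\S 1]{orlov}.  They form
  infinitely many isomorphism classes by Lemmas~\ref{distinct}
  and~\ref{cancel}.

  Both \(\kappa\) and \(\kappa^-\) are additive on products.  For \(k =
  -\infty\), use row 4.  Otherwise write \(k = k_0+k_1\) with \(0 \leq
  k_0 \leq 2\) and \(0 \leq k_1 \leq n-3\).  To obtain \((k,-\infty)\),
  use the row with invariants \((k_0,-\infty)\), and give \(T\) exactly
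  \(k_1\) factors of genus two, the others being of genus one.  To
  obtain \((-\infty,k)\), use the row with invariants
  \((-\infty,k_0)\), and replace genus two by genus zero.
\end{proof}

\section{Finiteness}

In this section \(X\) is a smooth projective variety of dimension
\(n\), and divisors have rational coefficients unless they are called
Weil or Cartier divisors.  A \emph{model} of \(X\) is a normal
\(\Q\)-factorial projective variety \(Y\) together with a birational
map \(X \rat Y\) whose inverse contracts no divisor.  Two varieties
equipped with rational maps from \(X\) are regarded as the same if
there is an isomorphism between them compatible with these maps.

We write \(D_Y\) for the pushforward to a model \(Y\) of a divisor
\(D\) on \(X\).  By the negativity lemma~\cite[Lemma 3.39]{km},
pushforward respects numerical equivalence.  It gives a surjection
\(N^1(X) \to N^1(Y)\), and dually an inclusion \(N_1(Y) \subset
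N_1(X)\).  In this way the curves on all models have classes in the
single space \(N_1(X)\), with \(D \cdot C = D_Y \cdot C\).

Given an ample divisor \(A\) on \(X\), say that a model \(Y\) is
\emph{\(A\)-klt} if \((Y,G_Y)\) is klt for every effective divisor \(G
\sim_\Q A\) on \(X\).  Such a \(Y\) is itself klt, and it is \(A'\)-klt
whenever \(A'\) and \(A-A'\) are ample.

\begin{proposition}
\label{finite}
Let \(A\) be an ample divisor and \(\Sigma\) a finite set of prime
divisors on \(X\).  There are only finitely many \(A\)-klt models \(Y\)
such that every prime divisor contracted by \(X \rat Y\) belongs to
\(\Sigma\).
\end{proposition}

We first explain why this finishes the proof of the theorem.

\begin{proof}[Proof of part \textup{(b)} of the Theorem]
  Choose the sign so that \(L = \pm K_X\) is big.  Let \(H\) be very
  ample, and fix a rational \(\epsilon > 0\) with \(\epsilon L \cdot
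  H^{n-1} < 1\).  An effective divisor \(G \sim_\Q \epsilon L\) has
  multiplicity at most \(G \cdot H^{n-1} < 1\) at every point, so
  \((X,G)\) is klt~\cite[Proposition 9.5.13]{lazarsfeld}.  Write
  \(\epsilon L \sim_\Q A + P\), with \(A\) ample and \(P\) effective.

  Suppose that \(D(Y) \cong D(X)\).  By~\cite[Theorem
  1.4(2)]{kawamata}, there are birational morphisms \(p : W \to X\) and
  \(q : W \to Y\) from a smooth projective variety such that \(p^*K_X
  \sim q^*K_Y\).  The effective divisors \(K_{W/X}\) and \(K_{W/Y}\)
  are then linearly equivalent.  They are equal, since the first is
  \(p\)-exceptional and so does not move.  Their components are the
  exceptional divisors of \(p\) and of \(q\) respectively.  Thus \(Y\)
  is a model of \(X\) on which no divisor is contracted, and \(p^*K_X =
  q^*K_Y\) if both canonical divisors are defined by the same rational
  form.

  An effective \(G \sim_\Q \epsilon L\) differs from \(\pm \epsilon
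  K_X\) by a rational multiple of a principal divisor.  Therefore
  \[
  p^*(K_X+G) = q^*(K_Y+G_Y),
  \]
  and \((Y,G_Y)\) is klt.  Taking \(G = G' + P\), with \(G' \sim_\Q A\)
  effective, shows that \(Y\) is \(A\)-klt.  As \(A\) does not depend
  on \(Y\), the result follows from Proposition~\ref{finite} with
  \(\Sigma = \emptyset\).
\end{proof}

To prove the proposition we run a minimal model program on all the
models at once.  We use the cone and contraction
theorems~\cite[Theorem 3.7]{km}, including the fact that every negative
extremal ray of a projective klt pair \((Y,\Delta)\) is spanned by a
curve \(C\) with \((K_Y+\Delta) \cdot C \geq -2\dim Y\).  Flips
exist~\cite[Corollary 1.4.1]{bchm}.  Flips and divisorial contractions
preserve \(\Q\)-factoriality and the klt condition, and the base of a
\(\Q\)-factorial Mori fiber space is
\(\Q\)-factorial~\cite[\S 3.7]{km}.

\begin{lemma}[cf.~\cite{hqz}]
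\label{index}
There is an integer \(N > 0\), depending only on \(X\) and \(A\), such
that \(ND\) is Cartier for every Weil divisor \(D\) on every \(A\)-klt
model.
\end{lemma}
\begin{proof}
  Let \(y\) be a closed point of an \(A\)-klt model \(Y\).  For a real
  valuation \(v\) centered at \(y\), let \(a(v)\) be its log
  discrepancy, let \(\mathfrak a_m \subset \cO_{Y,y}\) be the ideal of
  functions with \(v \geq m\), and put
  \[
  \vol(v) = \limsup_{m \to \infty}
  \frac{\dim_\C \cO_{Y,y}/\mathfrak a_m}{m^n/n!}.
  \]
  The local volume \(\widehat{\vol}(y,Y)\) is the infimum of \(a(v)^n
  \vol(v)\) over those \(v\) with \(a(v) < \infty\).  By a theorem of
  Xu and Zhuang, a \(\Q\)-Cartier Weil divisor on a klt variety has
  Cartier index at most \(n^n/\widehat{\vol}(y,Y)\) at \(y\);
  see~\cite[Corollary 1.4]{xuzhuang}, and~\cite[Theorem 2.4]{hqz} for
  this formulation.  It is therefore enough to show that
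  \(\widehat{\vol}(y,Y) \geq A^n\).

  Let \(t > 0\) be rational, with \(t^n \vol(v) < A^n\).  For \(m\)
  large and divisible, \(mA_Y\) is Cartier, and the subspace
  \(H^0(X,mA) \subset H^0(Y,mA_Y)\) has larger dimension than
  \(\cO_{Y,y}/\mathfrak a_{mt}\).  Hence some effective \(G \sim_\Q A\)
  has \(v(G_Y) \geq t\).  Since \((Y,G_Y)\) is klt, we get \(a(v) \geq
  t\).  Taking the supremum over \(t\) gives \(a(v)^n \vol(v) \geq
  A^n\).
\end{proof}

Assume that \(n \geq 1\).  Replace \(N\) by a multiple so that \(NA_Y\)
is also Cartier on every \(A\)-klt model, and set
\[
\Theta = K_X + A, \qquad \delta = \frac{1}{2nN}.
\]
Let \(\cM\) be the set of \((1+\delta)A\)-klt models.  A \emph{negative
ray} of \(Y \in \cM\) is an extremal ray \(R\) of \(\NE(Y)\) with
\(\Theta \cdot R < 0\).  Its \emph{generator} is the class \(c \in R\)
with \(\Theta \cdot c = -1\).  A \emph{step} \(Y \rat Y^+\) is the
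divisorial contraction or the flip of a negative ray.

\begin{lemma}
\label{rays}
If \(Y \in \cM\) and \(Y \rat Y^+\) is a step, then \(Y^+ \in \cM\).
Moreover, the generators of the negative rays of all members of \(\cM\)
form a finite set \(\cC \subset N_1(X)\).
\end{lemma}
\begin{proof}
  Let \(R\) be a negative ray of \(Y\).  Among the curves spanning
  \(R\), choose \(C\) of least degree with respect to an ample Cartier
  divisor on \(Y\).  Then
  \begin{equation}
  \label{length}
  (K_Y + \Delta) \cdot C \geq -2n
  \quad \text{for every klt pair } (Y,\Delta).
  \end{equation}
  This is clear if \((K_Y+\Delta) \cdot R \geq 0\), and otherwise it
  follows from the cone theorem and the minimality of \(C\).

  Taking \(\Delta = 0\) gives \(A \cdot C < -K_Y \cdot C \leq 2n\).
  Since \(N\Theta_Y\) is Cartier, we also have \(\Theta \cdot C \leq
  -1/N\).  Hence \((\Theta + \delta A) \cdot C < 0\).  A step along
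  \(R\) is thus a step of the minimal model program of the klt pair
  \((Y,G_Y)\), for every effective \(G \sim_\Q (1+\delta)A\).  All of
  these pairs remain klt, so \(Y^+ \in \cM\).

  Now fix divisors \(D_1,\dots,D_\rho\) whose classes form a basis of
  \(N^1(X)\), scaled so that each \(\delta A \pm D_i\) is ample.  Every
  member of \(\cM\) is \((A \pm D_i)\)-klt.  By~\eqref{length} we have
  \((\Theta \pm D_i) \cdot C \geq -2n\), and since \(\Theta \cdot C <
  0\), this gives \(|D_i \cdot C| \leq 2n\).  By Lemma~\ref{index}, the
  numbers \(D_i \cdot C\) have a common denominator independent of
  \(Y\) and \(C\).  So there are only finitely many possibilities for
  the class of \(C\).
\end{proof}

Let \(Y \rat Y^+\) be a step, with generator \(c\) and contraction \(Y
\to W\).  We record what the class \(c\) tells us about it.
\begin{itemize}
\item[(D)] If the step is divisorial, the divisor \(E\) which it
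  contracts is the only prime divisor on \(X\) with \(E \cdot c < 0\).
  Indeed, any other prime divisor has either been contracted on \(Y\)
  already, or fails to contain some curve of the ray.  Also \(c \notin
  N_1(Y^+)\), since \(E_{Y^+} = 0\).
\item[(F)] If the step is a flip, the curves contracted by \(Y^+ \to
  W\) are exactly those whose classes are negative multiples of \(c\).
  Indeed, \(N^1(W)\) is the hyperplane \(c^\perp\) in \(N^1(Y) =
  N^1(Y^+)\), and \(\Theta_{Y^+}\) is ample over \(W\).  There is at
  least one such curve.
\end{itemize}
In both cases \(c \notin \NE(Y^+)\).

Call \(Y \in \cM\) \emph{final} if \(\Theta_Y\) is nef, or if the
contraction of some negative ray of \(Y\) is of fiber type.

\begin{lemma}
\label{forward}
Every \(Y \in \cM\) can be taken to a final model in at most \(|\cC|\)
steps.
\end{lemma}
\begin{proof}
  The classes \(h \in N^1(X)\) with \(h_Y\) ample form a nonempty open
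  set.  Choose a rational one for which the numbers \(h \cdot c\), for
  \(c \in \cC\), are pairwise distinct.  We run the program with
  scaling of \(h\), starting from \(Y_0 = Y\) and \(t_0 = 0\).

  Suppose that \(h + t_j\Theta\) is nef on \(Y_j\), and that \(Y_j\) is
  not final.  Among the generators of its negative rays, let
  \(c_{j+1}\) be the one on which \(h\) is smallest, and put \(t_{j+1}
  = h \cdot c_{j+1}\).  Then \(t_{j+1} \geq t_j\), because \((h +
  t_j\Theta) \cdot c_{j+1} \geq 0\).  The class \(h + t_{j+1}\Theta\)
  is nonnegative on every negative ray, and on the part of \(\NE(Y_j)\)
  where \(\Theta \geq 0\), so it is nef by the cone theorem.  Let \(Y_j
  \rat Y_{j+1}\) be the step with generator \(c_{j+1}\).  As \(h +
  t_{j+1}\Theta\) vanishes on \(c_{j+1}\), it is pulled back from the
  base of the contraction, and so it is nef on \(Y_{j+1}\).

  Since \(c_{j+1} \notin \NE(Y_{j+1})\), consecutive generators are
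  different.  By the choice of \(h\), this forces \(t_1 < t_2 <
  \cdots\).  Hence no element of \(\cC\) is used twice.
\end{proof}

By (D), only finitely many prime divisors of \(X\) are contracted by
steps starting from members of \(\cM\).  Add them to \(\Sigma\), and
let \(\cM_\Sigma \subset \cM\) consist of the models on which no
divisor outside \(\Sigma\) is contracted.  This set is preserved by
steps.

\begin{lemma}
\label{backward}
Let \(W\) be a normal projective variety with a rational map from
\(X\).  At most \(2^{|\Sigma|}\) models \(Y \in \cM_\Sigma\) have a
negative ray whose contraction is the induced map \(Y \rat W\).
Consequently, a given model is obtained by one step from only finitely
many members of \(\cM_\Sigma\).
\end{lemma}
\begin{proof}
  Let \(f : Y \to W\) and \(f' : Y' \to W\) be two such contractions,
  and suppose that the same subset of \(\Sigma\) is contracted on \(Y\)
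  and on \(Y'\).  Then \(Y \rat Y'\) is an isomorphism in codimension
  one.  For \(H\) sufficiently ample on \(W\), it takes the ample
  divisor \(f^*H - \Theta_Y\) to the ample divisor \(f'^*H -
  \Theta_{Y'}\), so it is an isomorphism.  This proves the first claim.

  Now fix the result \(Y^+\) of a step, and let \(W\) be the base of
  the corresponding contraction.  If the step is divisorial, then \(W =
  Y^+\).  If it is a flip, then by (F) the contraction \(Y^+ \to W\) is
  determined by an element of \(\cC\).  There are thus finitely many
  possibilities for \(W\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{finite}]
  We use induction on \(n\), the case \(n=0\) being trivial.  Since
  \(A\) is arbitrary, it suffices to prove the statement for \(2A\)-klt
  models.  These belong to \(\cM\), so it is enough to show that
  \(\cM_\Sigma\) is finite.  By Lemmas~\ref{forward}
  and~\ref{backward}, we need only show that \(\cM_\Sigma\) contains
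  finitely many final models.  In doing so, we may fix the subset of
  \(\Sigma\) which is contracted.  All the models \(Y\) considered
  below are then isomorphic in codimension one.

  \medskip

  \emph{Models on which \(\Theta\) is nef.}  Let \(\mu : X' \to X\) be
  a projective log resolution of the union of the divisors in
  \(\Sigma\).  Write \(\mu^*A\), up to \(\Q\)-linear equivalence, as
  the sum of a general effective ample divisor \(A'\) and an effective
  \(\mu\)-exceptional divisor.  Put \(\Delta = A' + \sum E\), where
  \(E\) runs over the prime divisors contracted by \(X' \rat Y\).  The
  pair \((X',\Delta)\) is log canonical and does not depend on \(Y\).
  The pushforward of \(\Delta\) to \(Y\) is \(G_Y\), where \(G =
  \mu_*A' \sim_\Q A\).  So \((Y,G_Y)\) is klt and \(K_Y+G_Y\) is nef.

  On a common resolution, with maps \(p\) to \(X'\) and \(q\) to \(Y\),
  consider the \(q\)-exceptional divisor
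  \[
  Q = p^*(K_{X'} + \Delta) - q^*(K_Y+G_Y).
  \]
  The divisor \(p_*Q\) is supported on the \(E\), and its coefficients
  are their log discrepancies with respect to \((Y,G_Y)\), which are
  positive.  As \(-Q\) is \(p\)-nef, the negativity lemma gives \(Q
  \geq 0\).  That is, \(Y\) is a weak log canonical model of
  \((X',\Delta)\).  By~\cite[Theorem E]{bchm}, a log canonical pair on
  a smooth projective variety whose boundary contains a general ample
  \(\Q\)-divisor has only finitely many weak log canonical models.

  \medskip

  \emph{Models with a contraction of fiber type.}  Let \(f : Y \to Z\)
  be the contraction.  By Lemma~\ref{rays} we may fix the generator
  \(c\) of its ray, and by Lemma~\ref{backward} it suffices to show
  that there are finitely many possibilities for \(X \rat Z\).

  A prime divisor \(D \subset Y\) has \(D \cdot c > 0\) if it dominates
  \(Z\), and \(D \cdot c = 0\) otherwise, as one sees by restricting to
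  a general fiber.  A rational function lies in \(\C(Z)\) exactly when
  none of its poles on \(Y\) dominates \(Z\), that is, when its polar
  divisor on \(X\) has intersection number zero with \(c\).  Hence the
  subfield \(\C(Z) \subset \C(X)\) depends only on \(c\).  If it is
  \(\C\) we are done, so assume that \(\dim Z > 0\).

  Suppose that the prime divisor \(D\) does not dominate \(Z\).  By the
  contraction theorem and the equality \(f_*\cO_Y = \cO_Z\), a multiple
  of \(D\) is the pullback of an effective Cartier divisor.  So
  \(f(D)\) is a prime divisor, and
  \begin{equation}
  \label{valuations}
  \ord_D|_{\C(Z)} = e_D \ord_{f(D)}
  \end{equation}
  for a positive integer \(e_D\).  Every prime divisor of \(Z\) arises
  in this way.  If instead \(D\) dominates \(Z\), then \(\ord_D\) is
  trivial on \(\C(Z)\).  The valuations \(\ord_D\) are the same for all
  our models \(Y\), and therefore so are the integers \(e_D\) and the
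  valuations \(\ord_{f(D)}\).  In particular, all the bases \(Z\) are
  isomorphic in codimension one.

  Fix one of the contractions, \(f_0 : Y_0 \to Z_0\), and a projective
  resolution \(S \to Z_0\).  Each \(Z\) is a model of \(S\), and the
  divisors contracted on it are the exceptional divisors of \(S \to
  Z_0\).  Since \(\dim S < n\), it remains to find an ample divisor
  \(A_S\) on \(S\) such that every \(Z\) is \(A_S\)-klt.

  Take a common resolution of \(X\) and \(Y_0\), with maps \(p\) to
  \(X\) and \(q\) to \(Y_0\).  For a divisor \(G\) on \(S\), define a
  divisor on \(X\) by
  \[
  \widetilde G = p_*q^*f_0^*G_{Z_0}.
  \]
  This operation is linear, and it preserves effectivity and
  \(\Q\)-linear equivalence.  We have \(\widetilde G_{Y_0} =
  f_0^*G_{Z_0}\), and so by~\eqref{valuations} we have \(\widetilde G_Y
  = f^*G_Z\) for each of our contractions \(f : Y \to Z\).  Choose
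  \(A_S\) ample and so small that \(A - \widetilde{A_S}\) is ample, and
  fix an effective \(G' \sim_\Q A - \widetilde{A_S}\).

  Let \(G \sim_\Q A_S\) be effective, and put \(\Delta = (\widetilde G
  + G')_Y\).  The pair \((Y,\Delta)\) is klt because \(Y\) is
  \(A\)-klt.  Moreover \(-(K_Y+\Delta) \sim_\Q -\Theta_Y\) is
  \(f\)-ample, and \(\Delta \geq f^*G_Z\).  By Lemma~\ref{descent}
  below, \((Z,G_Z)\) is klt.  Thus \(Z\) is \(A_S\)-klt, and the
  induction is complete.
\end{proof}

\begin{remarks}
  The proof of (b) counts birational maps and not just varieties.  It
  shows that if \(\pm K_X\) is big, there are only finitely many
  \(K\)-equivalences \(X \rat Y\) to smooth projective varieties, up to
  isomorphism of the target.

  In each of the examples in (a), the partners we construct are
  birational to one another.  We do not know whether a smooth
  projective variety can have partners in infinitely many birational
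  classes.
\end{remarks}

The last lemma is a standard consequence of the canonical bundle
formula.

\begin{lemma}
\label{descent}
Let \((Y,\Delta)\) be a projective klt pair, and let \(f : Y \to Z\) be
a morphism to a normal \(\Q\)-factorial projective variety such that
\(f_*\cO_Y = \cO_Z\) and \(-(K_Y+\Delta)\) is \(f\)-ample.  If \(G\) is
an effective divisor on \(Z\) with \(f^*G \leq \Delta\), then \((Z,G)\)
is klt.
\end{lemma}
\begin{proof}
  For \(D\) sufficiently ample on \(Z\), the divisor \(f^*D -
  (K_Y+\Delta)\) is ample.  After adding to \(\Delta\) a general member
  of its \(\Q\)-linear system, we may assume that \(K_Y + \Delta
  \sim_\Q f^*D\).

  Let \(\nu : Z' \to Z\) be a projective resolution, and take the
  crepant pullback of \((Y,\Delta)\) to a resolution of \(Y\) which
  maps to \(Z'\).  For a prime divisor \(P \subset Z'\), let \(t_P\) be
  the log canonical threshold of the pullback of \(P\) with respect to
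  this pair, computed over the generic point of \(P\).  The
  discriminant is the divisor \(B' = \sum_P (1-t_P)P\).  The canonical
  bundle formula of Kawamata and Ambro~\cite[Theorem 0.2]{ambro} states
  that
  \[
  M' = \nu^*D - K_{Z'} - B'
  \]
  is nef once \(Z'\) is sufficiently high.  Choose such a \(Z'\) which
  is also a log resolution of \((Z,G)\).

  Since \((Y,\Delta)\) is klt, every \(t_P\) is positive, so the
  coefficients of \(B'\) are less than \(1\).  If \(P\) is a prime
  divisor on \(Z\) with coefficient \(\gamma\) in \(G\), then \(t_P
  \leq 1-\gamma\), because \(\Delta \geq f^*G\).  Thus \(G \leq
  \nu_*B'\).  The negativity lemma gives \(M' \leq \nu^*\nu_*M'\), and
  so
  \[
  \nu^*(K_Z+G) \leq \nu^*(K_Z + \nu_*B') = \nu^*D - \nu^*\nu_*M'
  \leq K_{Z'} + B'.
  \]
  Hence \((Z,G)\) is klt.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ambro}
Florin Ambro, \emph{Shokurov's boundary property}, J. Differential
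Geom. \textbf{67} (2004), no.~2, 229--255.

\bibitem{aneltoen}
Mathieu Anel and Bertrand To{\"e}n, \emph{D\'enombrabilit\'e des
classes d'\'equivalences d\'eriv\'ees de vari\'et\'es alg\'ebriques},
J. Algebraic Geom. \textbf{18} (2009), no.~2, 257--277.

\bibitem{bchm}
Caucher Birkar, Paolo Cascini, Christopher~D. Hacon, and James
McKernan, \emph{Existence of minimal models for varieties of log
general type}, J. Amer. Math. Soc. \textbf{23} (2010), no.~2, 405--468.

\bibitem{bondalorlov}
Alexei Bondal and Dmitri Orlov, \emph{Reconstruction of a variety from
the derived category and groups of autoequivalences}, Compositio Math.
\textbf{125} (2001), no.~3, 327--344.

\bibitem{bridgeland}
Tom Bridgeland, \emph{Flops and derived categories}, Invent. Math.
\textbf{147} (2002), no.~3, 613--632.

\bibitem{bridgelandmaciocia}
Tom Bridgeland and Antony Maciocia, \emph{Complex surfaces with
equivalent derived categories}, Math. Z. \textbf{236} (2001), no.~4,
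677--697.

\bibitem{cantatoguiso}
Serge Cantat and Keiji Oguiso, \emph{Birational automorphism groups and
the movable cone theorem for Calabi--Yau manifolds of Wehler type via
universal Coxeter groups}, Amer. J. Math. \textbf{137} (2015), no.~4,
1013--1044.

\bibitem{favero}
David Favero, \emph{Reconstruction and finiteness results for
Fourier--Mukai partners}, Adv. Math. \textbf{230} (2012), no.~4-6,
1955--1971.

\bibitem{fujita}
Takao Fujita, \emph{Cancellation problem of complete varieties},
Invent. Math. \textbf{64} (1981), no.~1, 119--121.

\bibitem{hqz}
Jingjun Han, Lu Qi, and Ziquan Zhuang, \emph{Boundedness in general
type MMP}, preprint (2025), arXiv:2506.20183.

\bibitem{hashizume}
Kenta Hashizume, \emph{Full termination of MMP for klt pairs with big
boundaries}, preprint (2026), arXiv:2609.33679.

\bibitem{kawamata}
Yujiro Kawamata, \emph{\(D\)-equivalence and \(K\)-equivalence}, J.
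Differential Geom. \textbf{61} (2002), no.~1, 147--171.

\bibitem{kawamatatoric}
Yujiro Kawamata, \emph{Derived categories of toric varieties II},
Michigan Math. J. \textbf{62} (2013), no.~2, 353--363.

\bibitem{km}
J\'anos Koll\'ar and Shigefumi Mori, \emph{Birational geometry of
algebraic varieties}, Cambridge Tracts in Mathematics, vol.~134,
Cambridge University Press, Cambridge, 1998.

\bibitem{lazarsfeld}
Robert Lazarsfeld, \emph{Positivity in algebraic geometry II},
Springer-Verlag, Berlin, 2004.

\bibitem{lesieutre}
John Lesieutre, \emph{Derived-equivalent rational threefolds}, Int.
Math. Res. Not. IMRN (2015), no.~15, 6011--6020, arXiv:1311.0056.

\bibitem{orlov}
D.~O. Orlov, \emph{Derived categories of coherent sheaves on abelian
varieties and equivalences between them}, Izv. Ross. Akad. Nauk Ser.
Mat. \textbf{66} (2002), no.~3, 131--158.

\bibitem{xuzhuang}
Chenyang Xu and Ziquan Zhuang, \emph{Uniqueness of the minimizer of the
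normalized volume function}, Camb. J. Math. \textbf{9} (2021), no.~1,
149--176.

\bibitem{termination}
\emph{Termination and finiteness of log canonical MMPs with an ample
divisor in the boundary}, preprint (2026), arXiv:2612.37599.

\end{thebibliography}

\end{document}
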